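\documentclass[prb,aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Supersolid ground state of the spin-1/2 quantum lattice gas
on the body-centered cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spin-1/2 XXZ model with first- and second-neighbor
couplings on the body-centered cubic lattice has a supersolid phase.
This model is the quantum lattice gas of Liu and Fisher, for which Ueda and
Totsuka evaluated a necessary condition for supersolidity by spin-wave and
Ising expansions. We fix the transverse couplings, with $J_2^\perp<0$ and
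$J_1^\perp$ arbitrary, and take $J_2^z$ and $2J_1^z-3J_2^z$ large.
In an interval of fields just above the half-filled solid, every ground state
then has both checkerboard order and off-diagonal long-range order in the
thermodynamic limit. The condensate density is bounded below by a constant
times the distance from the first-order estimate of the critical field.
The result applies to the Liu--Fisher couplings once their longitudinal
parts are multiplied by a large common factor.
\end{abstract}
\maketitle

\section{Introduction}

Andreev and Lifshitz\cite{AL} and Chester\cite{Chester} proposed that
vacancies in a crystal of bosons can condense and produce a supersolid (SS).
The quantum lattice gas,\cite{MM} which is equivalent to a spin-1/2 XXZ model,
is the traditional setting for this idea. On the body-centered cubic (bcc)
lattice, mean-field theory gives an SS next to the half-filled
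solid.\cite{MT,LF} Such a prediction need not survive quantum fluctuations:
on the square lattice, simulations show phase separation in place of the
checkerboard SS.\cite{BS}

Ueda and Totsuka\cite{UT} examined the bcc model by computing the effective
interaction $\Gamma$ between vacancies to second order in $1/S$ and in
$1/J_1^z$. They found that the mean-field stability boundary hardly moves
deep inside the solid, whereas the solid itself appears unstable at the
parameters fitted to $^4$He. As they point out, $\Gamma>0$ is only a necessary
condition for a continuous transition into an SS. The model has also been
treated in the random-phase approximation,\cite{SG} and simulations have found
supersolids in other three-dimensional models.\cite{SK,OSK}

The classical proofs of condensation for hard-core lattice bosons use
reflection positivity and require half filling.\cite{KLS,ALSSY}
Reference~\onlinecite{ALSSY} includes a density modulation, but it is imposed
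by an external potential. Recently, ground-state condensation was proved for
the dilute hard-sphere gas in the continuum.\cite{OAI} That gas has no
crystalline order. We know of no earlier proof of an SS in the bcc lattice gas.

In this paper we give such a proof for $S=1/2$. Let $g$ be the minimal energy
of a crystal defect and $\mu$ the chemical potential of a vacancy, both in
units of the vacancy hopping. We show that the ground state is supersolid for
\[
 Cg^{-1/5}\le\mu\le\mu_0 ,
\]
where $C$ and $\mu_0$ depend only on $J_1^\perp/J_2^\perp$. In this region the
approximate criterion of Ref.~\onlinecite{UT} is replaced by a proof that both
orders exist.

Our strategy for off-diagonal order is that of Ref.~\onlinecite{OAI}. One
reroutes short pieces of world lines along a chain of cells, averages over
random chains that avoid bad cells, and bounds a second moment. Its antecedents
are unpredictable paths\cite{BPP,HM} and their use in
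Refs.~\onlinecite{PS,Abbe,GS}. Here the medium in which the bosons move is
itself a fluctuating crystal with a spontaneously broken symmetry. We control
it by an operator inequality built on Dobrushin's shift
transformation;\cite{Dob} see Ref.~\onlinecite{YL} for a related Peierls
argument in gapless magnets. We also introduce auxiliary variables that make
the reroutings exactly independent. No theorem of Ref.~\onlinecite{OAI} is used.

Section~\ref{s:model} defines the model, and Sec.~\ref{s:formalism} introduces
its world lines. Section~\ref{s:solid} proves that defects are rare.
Section~\ref{s:gas} studies the vacancy gas, and Sec.~\ref{s:bec} bounds its
off-diagonal correlations. The theorem is stated and its proof completed in
Sec.~\ref{s:phase}, which can be read directly after Sec.~\ref{s:model}.
A percolation estimate is proved in the Appendix.

\section{Spin Hamiltonian and lattice gas}\label{s:model}

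\subsection{Model Hamiltonian}

The bcc lattice consists of $A=\Z^3$ and $B=A+\mathbf d$, where
$\mathbf d=(\frac12,\frac12,\frac12)$. All distances are taken in the maximum
norm. Each site has eight first neighbors on the other sublattice and six
second neighbors on its own. The Hamiltonian of Ref.~\onlinecite{UT} for
$S=1/2$ is
\begin{equation}\label{H}
 H=\sum_{i=1,2}\ \sum_{\langle xy\rangle_i}
 \left[J_i^zS_x^zS_y^z+J_i^\perp(S_x^xS_y^x+S_x^yS_y^y)\right]
 +\frac h2\sum_xS_x^z ,
\end{equation}
where $\langle xy\rangle_i$ runs over pairs of $i$th neighbors. It is invariant
under the translation by $\mathbf d$, which exchanges $A$ and $B$.

We assume $J_2^\perp<0$ and choose units with $J_2^\perp=-2$. Rotating the
$B$ spins by $\pi$ about the $z$ axis reverses the sign of $J_1^\perp$, so we
may write $J_1^\perp=-2t$ with $t\ge0$. We put $n_x=S_x^z+\frac12$,
$b_x=S_x^-$, and
\begin{equation}\label{mu}
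 h=h_c+2\mu,\qquad h_c=8J_1^z-6J_2^z-6|J_2^\perp| .
\end{equation}
The field $h_c$ is the edge of the solid at first order in the Ising
expansion.\cite{UT}

The sites in the box $[-L,L]^3$ are dynamical. Outside it we freeze $n_x=1$ on
$A$ and $n_x=0$ on $B$, and allow no hopping. Let $\Omega$ be the number of $A$
sites in the box, and $N_A,N_B$ the numbers of atoms on the two sublattices
there. Let $E_0$ be the lowest eigenvalue of $H$ over all particle numbers.

In the occupation basis the off-diagonal elements of $H$ are nonpositive.
By the Perron--Frobenius theorem, the ground space is spanned by vectors that
are each strictly positive on one class of configurations connected by hopping,
and zero elsewhere. The observables considered below preserve these classes.
It therefore suffices to treat one such normalized vector $\psi$.

\subsection{Defects and vacancies}

Space is tiled by tetrahedra made of one second-neighbor bond of $A$, one of
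$B$, and the four first-neighbor bonds between them. A first-neighbor bond
belongs to six tetrahedra and a second-neighbor bond to four. Hence, up to a
constant,
\begin{equation}\label{Htet}
 H=\sum_\triangle\Phi_\triangle
 -t\sum_{\langle xy\rangle_1}(b_x^\dagger b_y+\text{h.c.})
 -\sum_{\langle xy\rangle_2}(b_x^\dagger b_y+\text{h.c.})
 -(6-\mu)\sum_xn_x .
\end{equation}
If the $A$ and $B$ bonds of $\triangle$ carry $i$ and $j$ atoms, then
\[
 \Phi_\triangle=\frac{J_1^z}6\,ij
 +\frac{J_2^z}4\left(\one_{i=0}+\one_{j=0}-1\right).
\]
We say that $\triangle$ has \emph{type $A$} if $i>0=j$, and \emph{type $B$} if
$j>0=i$. In these cases $\Phi_\triangle=0$. Otherwise $\triangle$ is a
\emph{defect}, and
\begin{equation}\label{g}
 \Phi_\triangle\ge g:=\min\left\{\frac{J_2^z}4,\ \frac{2J_1^z-3J_2^z}{12}\right\}.
\end{equation}
We assume $g>0$. Two tetrahedra with a common face share a second-neighbor
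bond. If neither is a defect, they have the same type. Thus the type is constant
on any connected region that meets no defect.

In a region of type $A$, the sublattice $B$ is empty. We call the empty $A$
sites \emph{vacancies}, and call two $A$ sites \emph{adjacent} if they are
second neighbors. No two vacancies in such a region are adjacent. Put
$m_x=1-n_x$ and $v_x=b_x^\dagger$. Between configurations that are both of type
$A$ in the region, the terms of $H$ located there act as
\begin{equation}\label{Hvac}
 \sum_{x\sim y}K_{xy}-\mu\sum_xm_x,\qquad
 K_{xy}=(v_x^\dagger-v_y^\dagger)(v_x-v_y),
\end{equation}
where the first sum is over unordered adjacent pairs.

\section{General formalism}\label{s:formalism}

\subsection{World lines}

For a history $\omega=(\omega_s)_{|s|\le\tau}$ of configurations, let
\[
 W(d\omega)=\exp\Big[-\int_{-\tau}^{\tau}\big(H(\omega_s,\omega_s)-E_0\big)ds\Big]
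 \prod_{\text{hops}}|H(\omega_{s-},\omega_s)|\,ds .
\]
Then $\Prob(d\omega)=\psi(\omega_{-\tau})W(d\omega)\psi(\omega_\tau)$ is a
probability measure. It describes a stationary reversible Markov chain with
one-time law $\psi^2$.

\begin{lemma}\label{FK}
Let $\cS$ be a set of configurations and $V$ a real function on it. Let $H_w$
be obtained by multiplying the hopping amplitudes by weights
$w(\eta,\eta')=w(\eta',\eta)\ge1$. If $H_w-V-E_0\ge-a$ as a quadratic form on
the span of $\cS$, then for every time interval $I$,
\[
 \E\Big[\one\{\omega_s\in\cS\text{ for all }s\in I\}\,
 e^{\int_IV(\omega_s)ds}\prod_{\text{hops in }I}w\Big]\le e^{a|I|}.
\]
\end{lemma}
\begin{proof}
With $P$ the projector on this span, the left side equals
$\langle P\psi,e^{-|I|P(H_w-V-E_0)P}P\psi\rangle$.
\end{proof}

\subsection{Cells and rare events}

For small $\mu>0$ we use the scales
\begin{equation}\label{scales}
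 \ell=\lceil\xi\mu^{-1/2}\rceil,\qquad \tau=\delta\ell^2,\qquad
 T=\lambda^2\ell^2\le\tau/2 ,
\end{equation}
where $\xi$ is large and $\delta,\lambda$ are small. Two more large constants,
$M$ and $M_1$, enter in Sec.~\ref{s:bec}. The parameters are fixed in the order
\[
 M,\quad \varepsilon,\quad \xi,\quad \delta,\quad M_1,\quad \lambda,
\]
and then $\mu$ is taken small, so that $\ell$ is large. Constants $C$ may depend
on $t$, and on $\xi$ and $\delta$ once these are fixed. Any dependence on
$M,M_1,\lambda$ is displayed. They never depend on $\mu$, $g$ or $L$.

A \emph{cell} is a point $c\in\ell\Z^3$, and $Q_c^r=\{x:|x-c|\le r\ell\}$.
A cell is \emph{bulk} if $Q_c^{20}$ lies in the box. A finite set $\cA$ of cells
is \emph{separated} if their mutual distances are at least $100\ell$. We write
$k=|\cA|$. A family of events $(B_c)$ is \emph{$\varepsilon$-rare} if
\[
 \Prob\Big(\bigcap_{c\in\cA}B_c\Big)\le\varepsilon^k
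 \quad\text{for every separated }\cA .
\]
The union of $j$ such families is $j\varepsilon^{1/j}$-rare: assign each cell to
one family, and keep the family used most often. For an arbitrary finite $\cA$
the bound holds with $\varepsilon^{k/100^3}$. Thus a fixed number of unions is
harmless if $\varepsilon$ can be made arbitrarily small.

\section{Stability of the solid}\label{s:solid}

\begin{lemma}\label{contour}
Let $R$ be a finite set of tetrahedra and $D_R$ the number of defects in it.
For $g\ge C$,
\[
 H-E_0\ge\tfrac12gD_R-C|R| .
\]
\end{lemma}

\begin{proof}
\emph{Contours.} Take the closed neighborhood of radius $10$ of each defect.
The connected components of their union are the \emph{contours}. Let $\Gamma$ be
the union of the contours generated by at least one defect in $R$. Let
$D\ge D_R$ be the number of defects that generate $\Gamma$.

Identify the types $A,B$ with $0,1$ modulo $2$. The complement of a contour in
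$\mathbb R^3$ has components with connected boundaries, because $\mathbb R^3$ is
unicoherent. The type is constant on each such boundary. For $x\notin\Gamma$,
count the contours $\gamma\subset\Gamma$ for which the component containing $x$
and the unbounded component have different boundary types. Let
$\sigma(x)\in\{0,1\}$ be the parity of this number.

The function $\sigma$ is locally constant off $\Gamma$ and vanishes at infinity.
By construction, $\text{type}+\sigma$ takes a single value just outside each
contour $\gamma\subset\Gamma$. Extend it to $\gamma$ by that value, and call it
the \emph{corrected type}. It is defined and locally constant within distance
$6$ of $\Gamma$. Indeed, the part of this neighborhood outside $\Gamma$ is at
distance more than $4$ from every defect.

\emph{Removal.} Move the occupation of each site $x$ with $\dist(x,\Gamma)>2$
to $x+\sigma(x)\mathbf d$, and discard the other occupations. No two sites have
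the same image. The sites that are not images lie within $5/2$ of $\Gamma$.
Fill them according to the perfect solid of the corrected type.

A new tetrahedron consisting of four images is a translate of an old one whose
vertices are outside $\Gamma$. Any other new tetrahedron contains a refilled
site. Its bond on the sublattice opposite to the corrected type is empty. Its
other bond either contains a refilled atom or is a translate of a nonempty old
bond. So it is not a defect. Thus $\sum\Phi_\triangle$ decreases by at least
$gD$, while the particle number changes by at most $CD$.

The frozen exterior is preserved. To see this, note that all defects lie within
distance $1$ of the box. From an exterior point $y$, follow a coordinate ray
away from the box. Along it the distance to $\Gamma$ never falls more than $1$
below its initial value. Hence $\sigma(y)=0$ if $\dist(y,\Gamma)>1$, so no
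occupation is shifted into or out of the box. If $y$ is refilled, follow the ray
until the distance to $\Gamma$ is $3$. There $\sigma=0$ and the type is $A$, so
the corrected type at $y$ is $A$.

\emph{Energy.} It suffices to test the inequality on vectors $\phi\ge0$.
Decompose $\phi=\sum_o\phi_o$ according to the data $o$ consisting of $\Gamma$
and the occupations within distance $8$ of it. For fixed $o$ the removal map is
injective. It carries $\phi_o$ to a vector $\phi_o'$ of the same norm, and
\[
 E_0\|\phi\|^2\le\sum_o\langle\phi_o',H\phi_o'\rangle .
\]
Call a hop \emph{far} if its bond is at distance more than $20$ from $R$ and
from $\Gamma$. A far hop preserves $o$, so its reverse is also far. The removal
map carries it to a hop with the same amplitude. We drop all other hopping terms
on the right, since they are nonpositive.

A configuration admits at most $C(|R|+D)$ hops that are not far. By
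$2\phi(\eta)\phi(\eta')\le\phi(\eta)^2+\phi(\eta')^2$, their contribution to
$\langle\phi,H\phi\rangle$ is at least $-C\langle\phi,(|R|+D)\phi\rangle$.
Altogether $\langle\phi,(H-E_0)\phi\rangle\ge
\langle\phi,[(g-C)D-C|R|]\phi\rangle$.
\end{proof}

A cell is \emph{clean} if no defect meets $Q_c^{16}$ at any time in
$[-\tau,\tau]$. The type in this cube is then constant in space and time.
If it is $A$, we call the cell \emph{$A$-clean}.

\begin{lemma}\label{clean}
For every $\varepsilon>0$ there is a constant $C_1$ such that, for
$g\ge C_1\ell^{10}$, the events ``$c$ is not clean'' are $\varepsilon$-rare.
\end{lemma}

\begin{proof}
Let $R_c$ consist of the tetrahedra meeting $Q_c^{16}$. Put
$R=\bigcup_{c\in\cA}R_c$ and $a=\ell^{-5}$. Since $H\ge E_0$,
Lemma~\ref{contour} gives $H-E_0\ge a(\frac12gD_R-C|R|)$.

Give weight $w$ to each hop between a configuration $\eta$ with $D_{R_c}=0$ and
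a configuration $\eta'$ with $D_{R_c}>0$. For each $c$, there are at most
$C|R_c|$ such hops from $\eta$ and at most $C$ from $\eta'$. Using
$2w|\phi(\eta)\phi(\eta')|\le a|\phi(\eta)|^2+w^2a^{-1}|\phi(\eta')|^2$, we get
\[
 H_w-E_0\ge\left(\tfrac12ag-Cw^2a^{-1}\right)D_R-Ca|R| .
\]
Choose $w^2=a^2g/(4C)$ and $V=agD_R/4$. Since $a|R|\tau\le Ck$, the expectation
in Lemma~\ref{FK} is at most $e^{Ck}$. A cell that is not clean either has a
weighted hop or contains a defect at all times. It contributes a factor of at
least $\min\{w,e^{ag\tau/2}\}$, which is arbitrarily large for large $C_1$.
\end{proof}

\section{The dilute gas of vacancies}\label{s:gas}

\subsection{Local energy inequalities}

Let $\cA$ be a separated set of bulk cells. Let $\cS$ consist of the
configurations of type $A$ throughout $Q_c^{16}$ for all $c\in\cA$.
Write $N_c^r$ for the number of vacancies in $Q_c^r$.

\begin{lemma}\label{energy}
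For a suitable $\xi$ there is a constant $K_1\ge1$ such that, for large $\ell$,
the following inequalities of forms hold on the span of $\cS$:
\begin{align}
 H-E_0&\ge\ell^{-2}\sum_{c\in\cA}\left(\ell-K_1N_c^1\right),\label{low}\\
 H-E_0&\ge\ell^{-2}\sum_{c\in\cA}\left(N_c^{13}-K_1\ell\right).\label{up}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{low} we insert vacancies. Let $P_x$ project on the configurations
with no vacancy adjacent to $x$, and put $X_x=v_xP_x$. On $\cS$, the hopping
term $v_x^\dagger v_y$ in \eqref{Hvac} becomes $X_x^\dagger X_y$. In this
paragraph and the next, $H$ denotes its compression to the span of $\cS$.
Take a smooth nonzero function $\chi$ supported in $|x|\le\frac12$, and set
\[
 \theta_x=\ell^{-1}\sum_{c\in\cA}\chi\big((x-c)/\ell\big),\qquad
 Y=\sum_x\theta_xX_x,\qquad
 U_\varphi=\exp\left(e^{i\varphi}Y^\dagger-e^{-i\varphi}Y\right).
\]
The unitary $U_\varphi$ preserves the span of $\cS$. Average
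$U_\varphi^\dagger HU_\varphi\ge E_0$ over $\varphi$. The odd orders in $\theta$
vanish. The fourth-order Taylor remainder is a sum of local commutators and has
norm at most $Ck\ell^3\ell^{-4}$.

The second-order term is the Hermitian part of
$\sum_{x,y}\theta_x\theta_y[X_x,[H,X_y^\dagger]]$. Each double commutator is
bounded, has bounded range, and conserves the number of vacancies in its
support. If that support contains no vacancy, it equals the one-vacancy matrix
element $(-\Delta-\mu)_{xy}$, where $\Delta$ is the Laplacian on $\Z^3$.
Its difference from this number is therefore bounded, as a form, by $C$ times
the local number of vacancies. We obtain
\[
 H-E_0\ge\mu\sum_x\theta_x^2-\sum_{x\sim y}(\theta_x-\theta_y)^2
 -\frac{Ck}\ell-\frac C{\ell^2}\sum_cN_c^1 .
\]
The first term is at least $\xi^2k/(C\ell)$, and the gradient sum is at most
$Ck/\ell$. Large $\xi$ gives \eqref{low}.

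For \eqref{up} we first show that a cube $q\subset A$ of dyadic side $r$,
containing $N_q$ vacancies, satisfies
\begin{equation}\label{dyson}
 \sum_{x\sim y\text{ in }q}K_{xy}\ge\frac{N_q(N_q-1)}{Cr^3}.
\end{equation}
We use the subdivision method.\cite{LY} For a configuration $\eta$, the function
$f_\eta(x)=(v_x\phi)(\eta)$ vanishes at the vacancies of $\eta$, and
$\langle\phi,K_{xy}\phi\rangle=\sum_\eta|f_\eta(x)-f_\eta(y)|^2$.
Effective resistances in three-dimensional cubes are uniformly bounded.
Hence a function that vanishes somewhere in a cube of side $r'$ has Dirichlet
energy at least $(Cr'^3)^{-1}\sum|f|^2$ there. Summing over $\eta$ shows that
each vacancy sharing this cube with another costs at least $(Cr'^3)^{-1}$.

Both sides of \eqref{dyson} commute with $N_q$. For $N_q\ge2$, divide $q$ into
equal dyadic subcubes whose number lies between $N_q/16$ and $N_q/2$. At least
half of the vacancies share a subcube with another. This proves \eqref{dyson}.

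Now let $0\le\chi\le1$ be smooth, equal to $1$ for $|x|\le13$, and zero for
$|x|\ge14$. Put $\rho_x=1-\frac12\sum_c\chi((x-c)/\ell)^8$. Apply at each $A$
site the amplitude-damping channel that fills a vacancy with probability
$1-\rho_x^2$. It preserves states supported on $\cS$, and its adjoint sends
$v_x\mapsto\rho_xv_x$ and $m_x\mapsto\rho_x^2m_x$. The resulting state has
energy at least $E_0$. By \eqref{Hvac},
\[
 H-E_0\ge\sum_{x\sim y}(1-\rho_x\rho_y)K_{xy}
 -\sum_xm_x\left[\mu(1-\rho_x^2)-\rho_x\Delta\rho_x\right].
\]
Partition $A$ into cubes $q$ of dyadic side $r$, with $\ell^2\le r^3<8\ell^2$.
Let $\chi_q$ be the maximum of the rescaled cutoff within distance $1$ of $q$.
On $q$, the square bracket is at most $C\chi_q^6\ell^{-2}$.

If $\chi_q\ge Cr/\ell$, the cutoff is at least $\chi_q/2$ throughout $q$.
By \eqref{dyson}, this cube contributes at least
\[
 \ell^{-2}\left[C^{-1}\chi_q^8N_q(N_q-1)-C\chi_q^6N_q\right]
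 \ge\ell^{-2}\left(\chi_q^8N_q-C\right).
\]
There are at most $C\ell$ relevant cubes per cell. Those with $\chi_q<Cr/\ell$
together contribute at least $-C(r/\ell)^6\ell^{-2}\ell^3\ge-C/\ell$ per cell.
Since $\chi_q=1$ when $q$ meets $Q_c^{13}$, we obtain \eqref{up}.
\end{proof}

\subsection{Supply of trajectories}

Label the empty sites at time $-\tau$ and carry the labels along with the hops.
This defines their trajectories. Put $\kappa=1/(4K_1)$ and $K=100K_1$.
An $A$-clean bulk cell is \emph{regular} if:
\begin{itemize}
\item[(R1)] $N_c^{11}\le K\ell$ throughout $[-\tau,\tau]$;
\item[(R2)] at most $K\ell T$ hops occur within $Q_c^{11}$ during $[-T,T]$;
\item[(R3)] at least $\kappa\ell$ vacancies stay in $Q_c^2$ throughout
$[-\tau,\tau]$.
\end{itemize}

\begin{lemma}\label{regular}
For a suitable $\delta$ and any $\varepsilon>0$, the events ``$c$ is an
$A$-clean bulk cell but is not regular'' are $\varepsilon$-rare for large $\ell$.
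\end{lemma}

\begin{proof}
We repeatedly discard $e^{-\delta\ell}$-rare events. By Lemmas~\ref{FK} and
\ref{energy}, we may assume that the time averages over $[-\tau,\tau]$ obey
\begin{equation}\label{avg}
 \overline{N_c^1}\ge2\kappa\ell,\qquad\overline{N_c^{13}}\le2K_1\ell .
\end{equation}
Next give weight $e$ to each hop within $Q_c^r$. Since
$v_x^\dagger v_y+v_y^\dagger v_x\le m_x+m_y$, we have
$H_w-E_0\ge-12\sum_cN_c^r$ on $\cS$. Lemma~\ref{FK} lets us assume
\begin{equation}\label{hops}
 \#\{\text{hops within }Q_c^r\text{ during }I\}\le12\int_IN_c^r\,ds+\ell
\end{equation}
for $(r,I)=(13,[-\tau,\tau])$ and $(11,[-T,T])$. In particular, the number $J_c$
of hops in the first case is at most $48K_1\delta\ell^3+\ell$.

Let $f(x)=\min\{|x-c|/\ell,12\}$. Say that a labeled empty site \emph{escapes}
if $f$ oscillates by at least $1$ along its trajectory $z_i$. We count escapes
with the forward--backward martingale decomposition.\cite{LZ} Subtracting its
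compensator from $f(z_i(s))-f(z_i(-\tau))$ gives a martingale $\mathsf M_i$.
The reversed history gives a martingale $\widehat{\mathsf M}_i$. By
reversibility, the two compensators have the same integrand. Thus twice any
increment of $f(z_i)$ is the difference of an increment of $\mathsf M_i$ and one
of $\widehat{\mathsf M}_i$. An escape forces one of these martingales to reach
absolute value $\frac12$.

Stop each $\mathsf M_i$ when this happens, and put
$Y_c=2\sum_i\int\mathsf M_i(s-)\,d\mathsf M_i(s)$. Its jumps have size at most
$1/\ell$, so its quadratic variation satisfies $[Y_c]\le J_c/\ell^2$. Also
$\sum_i\mathsf M_i^2\le Y_c+J_c/\ell^2$ at the final time. The $Y_c$ of
separated cells have no common jumps. The inequality $e^{x-x^2}\le1+x$ for
$|x|\le\frac12$ and the stochastic exponential of $\sum_cY_c$ give
\[
 \E\exp\sum_{c\in\cA}\left(Y_c-[Y_c]\right)\le1 .
\]
We may thus assume $Y_c-[Y_c]\le\delta\ell$, and likewise in reversed time.
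The number of escapes is then at most $8\delta\ell+16J_c/\ell^2$. For small
$\delta$ and large $\ell$, this is at most $\kappa\ell$.

By \eqref{avg}, at some time $Q_c^1$ holds at least $2\kappa\ell$ vacancies.
Those that do not escape stay in $Q_c^2$, which proves (R3). At some time
$Q_c^{12}$ holds at most $2K_1\ell$ vacancies. Any other vacancy visiting
$Q_c^{11}$ escapes, so $N_c^{11}\le(2K_1+\kappa)\ell$ at all times.
This gives (R1) and, with \eqref{hops}, (R2).
\end{proof}

\subsection{Comparison with free walks}

Let $\nu$ be the law of the random walk on $A$ with generator $\Delta$, summed
over its starting point. Its transition kernel satisfies
$p_s(x,y)\le Cs^{-3/2}$.

A path $z$ on $A$ inside the box is \emph{admissible} for a history
$\omega^\circ$ if, at all times, $z(s)$ and its six adjacent sites are occupied
and its eight first neighbors are empty. Two paths \emph{touch} if at some time
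they coincide or are adjacent. Removing the atoms along admissible paths
$z_1,\dots,z_r$ that do not touch gives a history $\omega$. By \eqref{Htet},
\begin{equation}\label{factor}
 W(d\omega)=W(d\omega^\circ)\prod_{i=1}^re^{2\mu\tau}\nu(dz_i).
\end{equation}
We call a vacancy trajectory of this kind \emph{free}, and call the inverse
operation \emph{filling} it. Filling a free vacancy does not change which other
vacancies are free. In an $A$-clean cell, every vacancy that stays in
$Q_c^{15}$ is free.

\begin{lemma}\label{ghost}
Let $\cA$ be a separated set of bulk cells. For each $c\in\cA$, let $\sum_c$
denote the sum over ordered $r_c$-tuples of distinct free vacancies that stay in
$Q_c^{10}$. Let $F_c\ge0$ depend on their paths during $[-T,T]$ and on the
history $\omega^\circ$ in $Q_c^{20}$ obtained by filling them. Then
\[
 \E\prod_{c\in\cA}\Big(\one\{c\text{ regular}\}\,{\textstyle\sum_c}F_c\Big)
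 \le\prod_{c\in\cA}(C\ell^{-2})^{r_c}
 \sup_{\omega^\circ}\int F_c\,d\nu^{\otimes r_c},
\]
where the integral is over paths on $[-T,T]$.
\end{lemma}

\begin{proof}
Fill all the tuples and use \eqref{factor}. Of regularity we keep only (R1) at
times $\pm\tau$. For a configuration $\eta$ and a list $\mathbf x$ of positions
in the cubes $Q_c^{10}$, let $\Psi_\eta(\mathbf x)$ be the value of $\psi$ after
removing the atoms at $\mathbf x$. Set it to zero if the removal is impossible
or the bound in (R1) fails. Put
$u(\eta)^2=\sum_{\mathbf x}\Psi_\eta(\mathbf x)^2$. Then
$\|u\|^2\le\prod_c(K\ell)^{r_c}$.

Fix $\omega^\circ$. Bound each of the two outer pieces of each path by
$p_{\tau-T}\le C\ell^{-3}$, and use $e^{2\mu\tau}\le C$. The sums over the
positions at times $\pm\tau$ are then bounded by the Cauchy--Schwarz inequality.
The result is at most
\[
 u(\omega^\circ_{-\tau})\,u(\omega^\circ_\tau)
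 \prod_c(C\ell^{-3})^{r_c}\sup\int F_c\,d\nu^{\otimes r_c}.
\]
Finally,
\[
 \int u(\omega^\circ_{-\tau})W(d\omega^\circ)u(\omega^\circ_\tau)
 =\langle u,e^{-2\tau(H-E_0)}u\rangle\le\|u\|^2 ,
\]
because $E_0$ is the minimum over all particle numbers.
\end{proof}

\section{Condensation of the vacancies}\label{s:bec}

\subsection{Alternative routes}

Let $V_c=A\cap(c+[-\ell/2,\ell/2)^3)$. These cubes are disjoint and have
$\ell^3$ sites each. A bulk cell $c$ \emph{owns} the three edges $e=\{c,c'\}$
of $\ell\Z^3$ that leave it in the positive coordinate directions.

For $x^\pm\in A\cap Q_c^2$ and $y\in V_c\cup V_{c'}$, let $\beta^e_{x^-yx^+}$ be
the law of the walk conditioned to pass through $x^-,y,x^+$ at times $-T,0,T$
and to stay in $Q_c^3$. Let $\beta^e_{x^-x^+}$ be its average over uniform $y$.
Define
\[
 \pi_e=\sum_{x^\pm\in A\cap Q_c^2}p_{2T}(x^-,x^+)\,\beta^e_{x^-x^+}.
\]
This measure has total mass at most $C\ell^3$.

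We use three standard consequences of the local limit theorem and the invariance
principle for bridges. For small fixed $\lambda$ and large $\ell$, uniformly in
$x,y\in A\cap Q_c^2$:
\begin{itemize}
\item $p_T(x,y)\ge\ell^{-3}/C(\lambda)$;
\item the bridge from $x$ to $y$ in time $T$ stays in $Q_c^3$ with probability
at least $\frac12$;
\item its mean number of jumps, $T\sum_{y'\sim y}p_T(x,y')/p_T(x,y)$, is at
most $7T$.
\end{itemize}
The first two imply $d\pi_e/d\nu\le C(\lambda)$.

\begin{lemma}\label{touch}
Consider fixed trajectories, at most $N$ of which are in $Q_c^4$ at any time.
Suppose that they make at most $J$ jumps with an end in $Q_c^4$ during $[-T,T]$.
The paths that touch one of them have $\pi_e$-measure at most $C(TN+J)$.
\end{lemma}

\begin{proof}
By time reversal it suffices to treat $[-T,0]$. Each pair $(x^-,y)$ has weight
at most $\ell^{-3}$, and dropping the confinement costs a factor $2$. Write the
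path as $x^-+\zeta(s)$, where $\zeta$ is a bridge from $0$ to $y-x^-$.

Fix $\zeta$, with $j$ jumps. A first contact with a trajectory in $Q_c^4$ occurs
at the initial time, at a jump of $\zeta$, or at a jump of that trajectory.
So at most $7[(j+1)N+J]$ values of $x^-$ give a contact. Average over $\zeta$
and sum over the at most $C\ell^3$ displacements $y-x^-$.
\end{proof}

If $\omega^\circ$ is obtained by filling free vacancies in a regular cell, it is
still $A$-clean and satisfies (R1) and (R2). For such a history,
Lemma~\ref{touch} gives
\begin{equation}\label{blocked}
 \pi_e(\text{not admissible for }\omega^\circ\text{ during }[-T,T])
 \le C\lambda^2\ell^3 .
\end{equation}

We now add random variables to the history in three steps.
\begin{enumerate}
\item Independently give each free vacancy $z$ at most one \emph{mark}. The mark
$e$, for an edge owned by $c$, has probability
\begin{equation}\label{mark}
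 \frac{M_1}\ell\,\frac{d\pi_e}{d\nu}\big(z|_{[-T,T]}\big)\,
 \one\{z(s)\in Q_c^2\text{ for }T\le|s|\le\tau\}.
\end{equation}
These probabilities sum to at most $C(\lambda)M_1/\ell<1$. An edge with at least
$M$ marked vacancies is \emph{active}. On it we \emph{select} the $M$ whose
positions at time $-T$ come first lexicographically.
\item Each endpoint $c$ of an edge has $6M$ numbered \emph{slots}. The selected
vacancies that lie in $V_c$ at time $0$ are assigned to slots by a uniformly
random injection. A used slot is placed at the position of its vacancy. The
unused slots are placed independently and uniformly in $V_c$.
\item Each selected vacancy on $e$ gets one \emph{route} through every slot at
either end of $e$. The route through its own slot is its actual path during
$[-T,T]$. The others are sampled independently from $\beta^e_{x^-yx^+}$, where
$x^\pm$ are its positions at $\pm T$ and $y$ is the position of the slot.
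\end{enumerate}
The \emph{base history} is obtained by filling all selected vacancies. An active
edge is \emph{open} if each of its routes is admissible for the base history and
touches no route that has both a different vacancy and a different slot.

\subsection{Abundance of open edges}

\begin{lemma}\label{open}
Given $M$ and $\varepsilon$, choose $M_1$ large, then $\lambda$ small, then
$\ell$ large. The events ``$c$ is regular and owns an edge that is not open''
are then $\varepsilon$-rare.
\end{lemma}

\begin{proof}
It suffices to treat one direction. Let $e$ be the corresponding edge of $c$.

\emph{Activity.} Consider a free vacancy that stays in $Q_c^2$, with positions
$x^\pm$ at $\pm T$, and fill it. Call it \emph{mobile} if $\beta^e_{x^-x^+}$
gives probability at least $\frac12$ to paths admissible for the filled history.
By \eqref{blocked}, the paths whose endpoints fail this test have
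$\nu$-measure at most $C\lambda^2\ell^3$. Apply Lemma~\ref{ghost} with $r_c=1$
and then Markov's inequality. The event that a regular cell has
$\kappa\ell/2$ or more immobile vacancies is $C\lambda^2$-rare. Otherwise, by
(R3), the number $R_c$ of mobile vacancies is at least $\kappa\ell/2$.

Let $Z_c$ be the number of vacancies marked $e$. We claim that
\begin{equation}\label{switch}
 \E\prod_{c\in\cA}R_c\one\{Z_c<M\}
 \le\Big(\frac{2\ell}{M_1}\Big)^k\,\E\prod_{c\in\cA}Z_c\one\{Z_c\le M\}
 \le\Big(\frac{2\ell M}{M_1}\Big)^k .
\end{equation}
Expand both products as sums over one vacancy per cell, and use \eqref{factor}.
Fix the filled history, its marks, and the outer pieces of these $k$ paths.
On the left, each middle piece has mass at most $p_{2T}(x^-,x^+)$. On the right,
mobility and \eqref{mark} give mass at least
$(M_1/2\ell)\,p_{2T}(x^-,x^+)$ to admissible middle pieces marked $e$.
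The replacement raises $Z_c$ by at most one and leaves the factors $\psi$
unchanged. This proves \eqref{switch}. Hence the events
$\{R_c\ge\kappa\ell/2,\ Z_c<M\}$ are $4M/(\kappa M_1)$-rare.

\emph{Contacts.} Only edges owned within $6\ell$ of $c$ have routes that can
touch a route of $e$. Their slots depend only on edges owned within $7\ell$ of
$c$. Specify which of the latter edges are active; the number of choices is an
absolute constant. Their selected vacancies form an $r$-tuple that stays in
$Q_c^{10}$, with $r\le CM$.

Apply Lemma~\ref{ghost} to these tuples. Take for $F_c$ the product of the
factors $(M_1/\ell)\,d\pi_{e_i}/d\nu$ and the conditional probability that steps
2 and 3 leave $e$ not open. Set $F_c=0$ unless the filled history is $A$-clean
and satisfies (R1) and (R2). The conditional probabilities multiply over
separated cells, because they involve disjoint auxiliary variables.

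Under $\bigotimes_i\pi_{e_i}$, the endpoint pairs are independent. The relevant
slots are independent and uniform in their cubes, and given all these data the
routes are independent. Thus a single route of $e$ has a marginal at most
$2\pi_e$, apart from the total masses of the other factors. Two routes with
different vacancies and different slots are independent.

For a given route, \eqref{blocked} bounds the failure of admissibility.
For a given pair of routes, condition on the second. Lemma~\ref{touch}, with
$N=1$ and a number of jumps of mean at most $CT$, bounds the contact measure by
$CT\le C\lambda^2\ell^3$. A union bound now gives
\[
 \int F_c\,d\nu^{\otimes r}\le C(M)\,\lambda^2\,(M_1/\ell)^r(C\ell^3)^r .
\]
By Lemma~\ref{ghost}, the events ``$c$ is regular and $e$ is active but not
open'' are $C(M,M_1)\lambda^2$-rare.
\end{proof}

\subsection{Off-diagonal order}

For distinct cells $c_1,c_2$, define
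\[
 \Theta(c_1,c_2)=\inf\ \E_{\gamma,\gamma'}\,(1+1/M)^{|\gamma\cap\gamma'|}.
\]
The infimum is over probability laws on self-avoiding paths of open edges from
$c_1$ to $c_2$. The paths $\gamma,\gamma'$ are independent samples, and
$|\gamma\cap\gamma'|$ counts their common edges. If no open path exists, put
$\Theta=\infty$.

\begin{lemma}\label{odlro}
Let $M\ge2$, and let $\Pi$ be a projector that is a function of $N_A-N_B$. Then
\[
 \sum_{x\in V_{c_1},\,y\in V_{c_2}}\langle\psi,\Pi b_x^\dagger b_y\psi\rangle
 \ge\frac{\ell^4}{C(\lambda,M,M_1)}\,
 \E\left[\frac{\Pi(\omega_0)}{\Theta(c_1,c_2)}\right].
\]
\end{lemma}

\begin{proof}
\emph{An exact conditional law.} Reveal the base history and its marks, the
active edges, the outer pieces of the selected vacancies, the slot positions,
and all routes. Do not reveal which route each selected vacancy follows.
The unrevealed variable is an injective assignment of the selected vacancies to
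slots. Let $n_c$ be the number assigned to $c$.

Combine \eqref{factor} and \eqref{mark}. The actual middle piece of a selected
vacancy has weight proportional to $\beta^e_{x^-x^+}$, with a factor that
depends only on its endpoints. Its midpoint is uniform, as is an unused slot.
Given the midpoint, it has the same law as an auxiliary route. The selection
rule and the factors $\psi$ involve revealed data only. The conditional weight
of an assignment is therefore proportional to
\begin{equation}\label{assign}
 \prod_c(6M-n_c)!\ \times\
 \one\{\text{the chosen routes are admissible and do not touch}\}.
\end{equation}
The factorials come from the random injections in step 2.

Openness is determined by the revealed data. Reveal also the assignments on all
edges that are not open, and call the resulting $\sigma$-field $\cF$. For the
remaining vacancies, the indicator in \eqref{assign} imposes nothing beyond
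injectivity.

Suppose that $K_c$ slots remain available at $c$ and that $j_c$ of the remaining
vacancies choose $c$. There are $K_c!/(K_c-j_c)!$ ways to assign them, and each
has weight $(K_c-j_c)!$. The product does not depend on $j_c$. Consequently,
given $\cF$:
\begin{itemize}
\item each selected vacancy on an open edge chooses either end with probability
$\frac12$, independently of the others;
\item given these choices, the used available slots form independent uniformly
random subsets of sizes $j_c$.
\end{itemize}
At an end of an open edge, the slots are distinct sites occupied in the base
history. Thus these subsets determine $\omega_0$ injectively.

\emph{Moving one vacancy.} Let $j=(j_c)$, and let $\mathbf e_c$ be the unit
vector at $c$. Let $P_i$ be the conditional law of $j-\mathbf e_{c_i}$, for
$i=1,2$. We show that
\begin{equation}\label{aff}
 \sum_j\sqrt{P_1(j)P_2(j)}\ge1/\Theta(c_1,c_2).
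\end{equation}
Take an open path $\gamma$ from $c_1$ to $c_2$. On each of its edges, pick one
of the $M$ vacancies uniformly and force it to choose the end that comes first
along $\gamma$. The new law of the choices has density
$\mathcal L_\gamma=\prod_{e\in\gamma}(2a_e/M)$, where $a_e$ is the number
choosing that end.

The factors belonging to different edges are independent and have mean one.
An edge common to two paths contributes $1\pm1/M$, according to their
orientations. Hence
\[
 \E[\mathcal L_\gamma\mathcal L_{\gamma'}\mid\cF]
 \le(1+1/M)^{|\gamma\cap\gamma'|}.
\]
The same bound holds if the picked vacancies are forced to the other ends.
Changing from the first rule to the second adds
$\mathbf e_{c_2}-\mathbf e_{c_1}$ to $j$.

Average over a law on paths, with overlap moment $\Theta'$. The law of
$j-\mathbf e_{c_1}$ under the first rule equals that of $j-\mathbf e_{c_2}$
under the second. Call it $P_*$. By Jensen's inequality,
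$\sum P_*^2/P_i\le\Theta'$ for $i=1,2$. Two applications of the Cauchy--Schwarz
inequality give
\[
 1=\Big(\sum P_*\Big)^2\le\sum\sqrt{P_1P_2}\ \sum\frac{P_*^2}{\sqrt{P_1P_2}}
 \le\Theta'\sum\sqrt{P_1P_2},
\]
which proves \eqref{aff}.

\emph{The density matrix.} Let $\eta$ have atoms at $x$ and $y$, and let
$\eta^x$ be $\eta$ with the atom at $x$ removed. Then
\[
 \langle\psi,\Pi b_x^\dagger b_y\psi\rangle
 =\sum_\eta\Pi(\eta^x)\,\psi(\eta^x)\psi(\eta^y).
\]
Let $G_{xy}$ be the event that a marked vacancy is at $x$ at time $0$ and an
unused slot is at $y$. Given the history, its probability is at most
\[
 \frac{C(\lambda)M_1}\ell\cdot\frac{6M}{\ell^3}=:\frac{C_2}{\ell^4}.
\]
Hence $\psi(\eta^x)^2\ge(\ell^4/C_2)\,\Prob(\omega_0=\eta^x,G_{xy})$.
The variable $\Pi(\omega_0)$ is $\cF$-measurable, since all selected vacancies
lie on $A$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{dm}
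 \langle\psi,\Pi b_x^\dagger b_y\psi\rangle\ge\frac{\ell^4}{C_2}\,
 \E\Big[\Pi(\omega_0)\sum_\eta
 \sqrt{\Prob(\omega_0=\eta^x,G_{xy}\mid\cF)\,
       \Prob(\omega_0=\eta^y,G_{yx}\mid\cF)}\Big].
\end{equation}
Sum over $x$ and $y$. On $\{\Theta<\infty\}$, keep only the terms for which they
are available slots at $c_1$ and $c_2$. For these terms, $G_{xy}$ follows from
$\omega_0=\eta^x$, and similarly for $G_{yx}$. Counting the uniform subsets, the
sum of the square roots equals
\[
 \sum_j\sqrt{P_1(j)P_2(j)}\ \prod_{i=1,2}\sqrt{(K_{c_i}-j_{c_i})(j_{c_i}+1)} .
\]
Each factor in the product is at least $1$ whenever $P_1(j)P_2(j)>0$.
Now use \eqref{aff}.
\end{proof}

\section{Phase diagram}\label{s:phase}

\subsection{Existence of the supersolid}

Let $\Pi$ project on the configurations with $N_A-N_B\ge0.9\,\Omega$, and let
$S_A^\pm$ be the sum of $S_x^\pm$ over the $A$ sites in the box. Recall that
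$\mu$ and $g$ are defined in \eqref{mu} and \eqref{g}, in units with
$J_2^\perp=-2$.

\begin{theorem}
For every $J_1^\perp$ there are constants $\mu_0,C_0>0$ with the following
property. If
\[
 0<\mu\le\mu_0\qquad\text{and}\qquad g\ge C_0\mu^{-5},
\]
then for all sufficiently large $L$, every ground state of \eqref{H} satisfies
\begin{align}
 \langle N_A-N_B\rangle&\ge0.99\,\Omega,\label{crystal}\\
 \langle S_A^+S_A^-\rangle\ge\langle\Pi\,S_A^+S_A^-\,\Pi\rangle
 &\ge C_0^{-1}\mu\,\Omega^2 .\label{cond}
\end{align}
\end{theorem}

\begin{proof}
Take $M$ and $\varepsilon_0$ from Lemma~\ref{paths} in the Appendix. Call a cell
\emph{bad} if it is not clean. Also call an $A$-clean bulk cell bad if it is not
regular or owns an edge that is not open. Only finitely many cells are bad.

Choose $\varepsilon$ small enough in Lemmas~\ref{clean}, \ref{regular} and
\ref{open}. By the remarks following \eqref{scales}, any $k$ given cells are
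then all bad with probability at most $\varepsilon_0^k$. This fixes the
constants and requires only that $\mu$ be small and $g\ge C_1\ell^{10}$.
The latter follows from $g\ge C_0\mu^{-5}$.

Neighboring clean cells have the same type, and cells far outside the box have
type $A$. A bulk cell joined to infinity by cells that are not bad is therefore
$A$-clean and regular. By Lemma~\ref{paths}(a), this has probability at least
$0.999$. In that case $V_c$ contains at least $\ell^3-K\ell$ atoms and
$V_c+\mathbf d$ contains none. Otherwise the difference of these two atom
numbers is at least $-\ell^3$. Summing over bulk cells proves \eqref{crystal}
for large $\ell$ and $L$. Since $N_A-N_B\le\Omega$, it follows that
$\Prob(\Pi(\omega_0)=1)\ge0.9$.

Now take distinct cells $c_1,c_2$ within $L/100$ of the origin. The paths
supplied by Lemma~\ref{paths}(b) consist of $A$-clean bulk cells that are not
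bad, so their edges are open. With probability at least $0.8$, both
$\Theta(c_1,c_2)\le40$ and $\Pi(\omega_0)=1$. Lemma~\ref{odlro} gives
\[
 \sum_{x\in V_{c_1},\,y\in V_{c_2}}\langle\psi,\Pi b_x^\dagger b_y\psi\rangle
 \ge\frac{\ell^4}{C(\lambda,M,M_1)} .
\]
There are at least $C^{-1}\Omega^2\ell^{-6}$ such pairs, and all other terms in
$\langle\Pi S_A^+S_A^-\rangle$ are nonnegative. Since $\ell^{-2}\ge\mu/C$, this
proves the second inequality in \eqref{cond}. The first holds because $\Pi$
commutes with the positive operator $S_A^+S_A^-$.
\end{proof}

The Hamiltonian does not distinguish the sublattices, and the translated
boundary condition gives the translated crystal. Thus \eqref{crystal} expresses
spontaneous breaking of translation symmetry. Inequality \eqref{cond} is
off-diagonal long-range order. The projector shows that this order resides in
the crystalline configurations, so the result cannot be explained by a mixture
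of a normal solid and a uniform superfluid. The lower bound is linear in $\mu$,
as is the dilute-gas prediction for the condensate density.\cite{UT}

\subsection{Range of couplings}

In general units, the theorem gives an SS for
\[
 (C_0/g)^{1/5}\le\frac{h-h_c}{|J_2^\perp|}\le\mu_0,\qquad
 g=\frac{\min\{3J_2^z,\ 2J_1^z-3J_2^z\}}{6|J_2^\perp|}.
\]
As $g\to\infty$, the lower end tends to $h_c$ and the width tends to a positive
constant. Reversing all spins gives an SS of interstitials at the opposite
fields.

The conditions $J_2^z>0$ and $2J_1^z>3J_2^z$ place the couplings in the
classical N\'eel region. Every ray of longitudinal couplings satisfying them
eventually enters the range of the theorem. In particular, this holds for
\[
 (J_1^z,J_2^z)=x\,(2.60,\,1.59),\qquad(J_1^\perp,J_2^\perp)=(-1,\,-0.5)
\]
with $x$ large. The Liu--Fisher fit to $^4$He is $x=1$.

We have not computed the constants, and the theorem does not decide the phase at
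$x=1$. It leaves a field interval of width $O(g^{-1/5})$ above $h_c$ untreated,
so it does not determine the order of the solid--SS transition. The case
$J_2^\perp>0$, in which Ref.~\onlinecite{UT} predicts condensation at nonzero
momentum, is also outside its scope.

\section{Summary}

We have proved that the spin-1/2 lattice gas on the bcc lattice has supersolid
ground states in a region of parameter space with nonempty interior. A contour
inequality shows that crystal defects are rare in space and imaginary time.
Two local energy inequalities then provide a dilute supply of vacancies.
These vacancies can be rerouted independently along the edges of a percolating
network, which yields a positive condensate density. The vacancy mechanism of
Andreev, Lifshitz and Chester is therefore realized in this model with all
quantum fluctuations included.

\appendix
\section{Paths that avoid the bad cells}

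We rescale the lattice of cells to $\Z^3$. Paths have nearest-neighbor steps.

\begin{lemma}\label{paths}
There are $M\ge2$ and $\varepsilon_0>0$ such that the following holds. Let
$\mathcal B\subset\Z^3$ be a random finite set with
$\Prob(\cA\subset\mathcal B)\le\varepsilon_0^{|\cA|}$ for all finite $\cA$.
\begin{itemize}
\item[(a)] A given site is joined to infinity outside $\mathcal B$ with
probability at least $0.999$.
\item[(b)] Let $|c_1-c_2|=n\ge1$. With probability at least $0.9$, both sites
are so joined, and there is a law on self-avoiding paths from $c_1$ to $c_2$
such that $\E_{\gamma,\gamma'}(1+1/M)^{|\gamma\cap\gamma'|}\le40$. These paths
avoid $\mathcal B$ and stay within $10n$ of $c_1$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Detours.} An $r$-cluster is a component of $\mathcal B$ when sites at
distance at most $r$ are linked. The \emph{hull} of a $1$-cluster consists of
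the sites that cannot be joined to infinity while avoiding that cluster. Its
\emph{shell} consists of the sites outside the hull at distance $1$ from the
cluster. The shell avoids $\mathcal B$. Kesten's theorem states that it is
connected by nearest-neighbor steps (Ref.~\onlinecite{Timar}, Theorem~4 of the
arXiv version).

A $1$-cluster of size $m$ whose hull contains a given site comes within distance
$m$ of that site. Counting connected sets, the probability that the site lies in
some hull is at most $\sum_{m\ge1}Cm^3(C\varepsilon_0)^m\le0.001$ for small
$\varepsilon_0$.

Suppose that the ends of a path lie in no hull. When the path first meets a
$1$-cluster, the preceding site belongs to its shell. So does the site following
the last visit to its hull. Join these two sites within the shell and continue
in the same way. After erasing loops we have a path that avoids $\mathcal B$.
Applying this to a straight ray proves (a).

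\emph{Reference paths.} We use the construction of Ref.~\onlinecite{HM}.
With independent variables $U_{j,l}$ uniform in $[-1,1]^2$, let
\[
 \mathsf S(i)=\sum_{a=0}^{i-1}\sum_{j\ge1}\frac{U_{j,\lfloor a/2^j\rfloor}}{2j^2}.
\]
The steps of $\mathsf S$ have norm less than $1$. Assume that the first
coordinate of $c_2-c_1$ has absolute value $n$, and set
\[
 y_i=c_1+\frac in(c_2-c_1)+\big(0,\mathsf S(\min\{i,n-i\})\big),\qquad0\le i\le n .
\]
Round these points to $\Z^3$ and join them by shortest paths. This gives a
reference path $\bar\gamma$ within distance $6n$ of $c_1$.

For an independent copy, $|y_i-y'_{i'}|$ is at least $|i-i'|$ and at least
$|y_i-y'_i|-2|i-i'|$. It is thus at least
$\frac12|i-i'|+\frac16|y_i-y'_i|$. Consequently,
\begin{equation}\label{enc}
 \sum_{z\in\bar\gamma}e^{-\dist(z,\bar\gamma')}\le CZ,\qquad
 Z=\sum_{i\ge0}e^{-|\mathsf S(i)-\mathsf S'(i)|/6}.
\end{equation}
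Condition on $\mathsf S'$ and on the $U_{j,l}$ whose dyadic blocks begin before
time $i$. For $a\ge4$, the interval $[i,i+a)$ contains a full block of length
$2^j\ge a/4$. Its variable is independent of the conditioning and enters
$\mathsf S(i+a)$ with coefficient $2^j/(2j^2)$. The conditional density of
$\mathsf S(i+a)$ is therefore at most $C(\log a)^4/a^2$.

This is summable in $a$. The conditional mean of the terms of $Z$ from time $i$
onward is thus bounded by a constant. Ordering the times in $Z^m$ and
conditioning successively gives $\E Z^m\le m!\,C^m$. Hence $\E e^{\alpha Z}\le2$
for some absolute $\alpha>0$.

\emph{Overlap after detours.} Except with probability $0.02$, the sites
$c_1,c_2$ lie in no hull, and no $1$-cluster with more than $n$ sites comes
within $6n$ of $c_1$. Restrict to this event, and let $\gamma,\gamma'$ be the
detoured paths. They stay within $10n$ of $c_1$.

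A site common to them either lies on both reference paths, or is within distance
$1$ of a $2$-cluster $D$ that comes within distance $1$ of both reference paths.
The number of common sites is at most the number for the reference paths plus
$27\sum_D|D|$.

Take $M$ with $(1+1/M)^{27}\le2$. Expand $\prod_D(1+2^{|D|})$ as a sum over
families of disjoint sets, and use the hypothesis on $\mathcal B$. For fixed
reference paths,
\[
 \E\prod_D2^{|D|}\le\exp\sum_{D'}(2\varepsilon_0)^{|D'|},
\]
where $D'$ runs over all $2$-connected sets within distance $1$ of both paths.
If such a set is within distance $1$ of $z\in\bar\gamma$, it has at least
$\dist(z,\bar\gamma')/2$ sites. The exponent is therefore at most
\[
 \sum_{z\in\bar\gamma}\ \sum_{m\ge\max\{1,\,\dist(z,\bar\gamma')/2\}}
 (C\varepsilon_0)^m
 \le\varepsilon'\sum_{z\in\bar\gamma}e^{-\dist(z,\bar\gamma')},
\]
with $\varepsilon'\to0$ as $\varepsilon_0\to0$.

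By \eqref{enc}, the mean of $(1+1/M)^{|\gamma\cap\gamma'|}$ over both
$\mathcal B$ and the paths, restricted to the event above, is at most
$\E e^{C(1/M+\varepsilon')Z}$. This is at most $2$ for large $M$ and small
$\varepsilon_0$. By Markov's inequality, the mean over the paths alone exceeds
$40$ with probability at most $0.05$. This proves (b).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} A.~F. Andreev and I.~M. Lifshitz, Sov. Phys. JETP {\bf 29}, 1107 (1969).
\bibitem{Chester} G.~V. Chester, Phys. Rev. A {\bf 2}, 256 (1970).
\bibitem{MM} T. Matsubara and H. Matsuda, Prog. Theor. Phys. {\bf 16}, 569 (1956).
\bibitem{MT} H. Matsuda and T. Tsuneto, Prog. Theor. Phys. Suppl. {\bf 46}, 411 (1970).
\bibitem{LF} K.-S. Liu and M.~E. Fisher, J. Low Temp. Phys. {\bf 10}, 655 (1973).
\bibitem{BS} G.~G. Batrouni and R.~T. Scalettar, Phys. Rev. Lett. {\bf 84}, 1599 (2000).
\bibitem{UT} H.~T. Ueda and K. Totsuka, \emph{Supersolid phase of
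three-dimensional spin- and hardcore-boson models}, arXiv:0911.2379.
\bibitem{SG} A. Stoffel and M. Gul\'acsi, arXiv:0810.0996; arXiv:0911.1220.
\bibitem{SK} T. Suzuki and N. Kawashima, arXiv:cond-mat/0611725.
\bibitem{OSK} T. Ohgoe, T. Suzuki, and N. Kawashima, arXiv:1110.5261.
\bibitem{KLS} T. Kennedy, E.~H. Lieb, and B.~S. Shastry, Phys. Rev. Lett. {\bf 61}, 2582 (1988).
\bibitem{ALSSY} M. Aizenman, E.~H. Lieb, R. Seiringer, J.~P. Solovej, and
J. Yngvason, Phys. Rev. A {\bf 70}, 023612 (2004).
\bibitem{OAI} OpenAI, \emph{Ground-state condensation in the dilute hard-sphere
gas}, preprint (September 24, 2026), github.com/openai/math.
\bibitem{BPP} I. Benjamini, R. Pemantle, and Y. Peres, Ann. Probab. {\bf 26}, 1198 (1998).
\bibitem{HM} O. H\"aggstr\"om and E. Mossel, Ann. Probab. {\bf 26}, 1212 (1998).
\bibitem{PS} Y. Peres and A. Sly, arXiv:1409.4490.
\bibitem{Abbe} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly, and N. Srivastava,
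Math. Stat. Learn. {\bf 1}, 227 (2018).
\bibitem{GS} C. Garban and T. Spencer, arXiv:2109.01617.
\bibitem{Dob} R.~L. Dobrushin, Funct. Anal. Appl. {\bf 2}, 302 (1968).
\bibitem{YL} C. Yin and A. Lucas, arXiv:2603.13212.
\bibitem{LY} E.~H. Lieb and J. Yngvason, Phys. Rev. Lett. {\bf 80}, 2504 (1998).
\bibitem{LZ} T.~J. Lyons and W. Zheng, Ast\'erisque {\bf 157--158}, 249 (1988).
\bibitem{Timar} \'A. Tim\'ar, Proc. Amer. Math. Soc. {\bf 141}, 475 (2013);
arXiv:0711.1713.
\end{thebibliography}
\end{document}
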